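\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[french,english]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{An Entropy Threshold for Horocycle Rigidity on Laminations by Hyperbolic Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\La$ be a compact lamination by hyperbolic Riemann surfaces of transverse entropy less than $1/2$. We prove that every probability measure invariant under its horocycle flow is invariant under its geodesic flow, so that these measures correspond bijectively to harmonic measures. We also prove that the minimal sets of the horocycle flow are the unit tangent bundles of the minimal sublaminations. Both statements can fail at entropy $1/2$.
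\end{abstract}
\begin{otherlanguage}{french}
\begin{abstract}
Soit $\La$ une lamination compacte par surfaces de Riemann hyperboliques, d'entropie transverse strictement inf\'erieure \`a $1/2$. Toute probabilit\'e invariante par son flot horocyclique est invariante par son flot g\'eod\'esique, et les ensembles minimaux du flot horocyclique sont les fibr\'es unitaires des sous-laminations minimales. La constante $1/2$ est optimale.
\end{abstract}
\end{otherlanguage}

\section*{Introduction}

This paper is about the horocycle flow on the unit tangent bundle $T^1\La$ of a compact lamination $\La$ by hyperbolic Riemann surfaces. When $\La$ is a single closed surface, this flow is minimal (Hedlund \cite{Hedlund}) and uniquely ergodic (Furstenberg \cite{Furstenberg}). For a minimal lamination it need be neither: the weak stable foliation of a suspended hyperbolic toral automorphism gives a circle of invariant tori (see \cite{MMV}). What is understood in general is the joint action of the horocycle and geodesic flows, by the following result of Bakhtin and Mart\'\i nez \cite{BM}.

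\begin{theorem*}
The projection $\pi:T^1\La\to\La$ induces a bijection between the probability measures invariant under both the geodesic and the horocycle flow and the harmonic probability measures on $\La$.
\end{theorem*}

We show that the horocycle flow alone can have further invariant measures only if the transverse dynamics has a definite amount of entropy, and we determine that amount. The entropy $\ent(\La)$, defined in Section 1, is the exponential growth rate in $R$ of the number of distinguishable leafwise disks of radius $R$. It is a version of the geometric entropy of Ghys, Langevin and Walczak \cite{GLW} that also keeps track of the Poincar\'e metric.

\begin{maintheorem}
Let $\La$ be a compact lamination by hyperbolic Riemann surfaces with $\ent(\La)<1/2$.
\begin{enumerate}
\item Every probability measure invariant under the horocycle flow is invariant under the geodesic flow. Hence $\pi$ induces a bijection between horocycle-invariant probability measures and harmonic probability measures.
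\item The minimal sets of the horocycle flow are exactly the unit tangent bundles of the minimal sublaminations of $\La$.
\item If $\ent(\La)=0$, every horocycle-invariant probability measure is invariant under $PSL(2,\R)$, that is, it comes from a holonomy-invariant transverse measure.
\end{enumerate}
There is a compact lamination of entropy exactly $1/2$ for which 1 and 2 are false.
\end{maintheorem}

Thus, below the threshold, the theorems of Hedlund and Furstenberg hold in the best form one could ask for. The horocycle flow is minimal if and only if $\La$ is, and it is uniquely ergodic if and only if $\La$ has a single harmonic measure. Nothing is assumed about the codimension, the transverse smoothness or the topology of the leaves.

The problem of extending Hedlund's theorem was raised by Mart\'\i nez, Matsumoto and Verjovsky \cite{MMV}. The known positive results use either loops in the leaves \cite{ADMV1,Matsumoto1} or a special transverse structure, such as that of a flat projective bundle \cite{BG,BEW}. The closest to ours is due to Alcalde Cuesta, Dal'Bo, Mart\'\i nez and Verjovsky \cite{ADMV2}, who prove minimality and unique ergodicity for minimal Riemannian foliations. They ask whether the horocycle flow is uniquely ergodic for every minimal foliation with a unique transverse invariant measure. Statement 3 answers this affirmatively in zero entropy. We do not settle it in positive entropy.

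In Section 1 we define the entropy and collect three elementary lemmas.

Invariance under the geodesic flow is proved in Section 2. The underlying mechanism is Ratner's shearing of nearby horocycles \cite{Ratner}. On a single hyperbolic manifold, Sarig \cite{Sarig} and Landesberg--Lindenstrauss \cite{LL} obtain extra invariance from loops met by a geodesic. Our leaves may have no loops, and we use a pigeonhole argument instead. A horocyclic arc of length $T$ fits in a disk of radius about $2\log T$. So if the entropy is less than $1/2$, two points of the arc have indistinguishable disks of that radius, and comparing them produces the shear.

In Section 3 we prove statements 2 and 3. Here we use the idea, due in the homogeneous setting to Ratner and to Margulis--Tomanov \cite{MT}, of passing to the opposite horocycle flow by means of entropy.

Section 4 contains the example of entropy $1/2$. In Section 5 we apply the Main Theorem to smooth foliations and to actions of surface groups, and we prove an almost everywhere substitute that is valid for any entropy.

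\section{The entropy of a hyperbolic surface lamination}

\subsection{Flows and parametrizations}

Throughout, $\La$ is a compact lamination by hyperbolic Riemann surfaces and $d$ is a distance inducing its topology. The Poincar\'e metrics of the leaves vary continuously \cite{Candel}, so $PSL(2,\R)$ acts continuously on $T^1\La$. We write $g_t$ for the geodesic flow, $h_u$ for the unstable horocycle flow and $h^+_u$ for the stable one, so that $g_th_u=h_{e^tu}g_t$. We prove the Main Theorem for $h$; the map $v\mapsto -v$ transfers it to $h^+$. For the correspondence between $PSL(2,\R)$-invariant measures and holonomy-invariant measures, see \cite{Martinez}.

Let $\Hy$ be the upper half-plane and $\rho$ its distance, given by
\begin{equation}\label{eq:dist}
\cosh\rho(z,w)=1+\frac{|z-w|^2}{2\im z\,\im w}.
\end{equation}
Let $D(p,R)$ be the closed disk of center $p$ and radius $R$. A \emph{parametrization} is an orientation-preserving, locally isometric covering $\varphi:\Hy\to L$ of a leaf. Each $v\in T^1\La$ determines the parametrization $\varphi_v$ that takes the downward unit vector at $i$ to $v$. We orient the horocycles so that
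$$\varphi_v(u+ie^{-t})=\pi(g_th_uv).$$
By compactness, all parametrizations have a common modulus of continuity. On $T^1\La$ we use the distance
$$d(v,w)=\max_{0\le t\le1}d(\pi g_tv,\pi g_tw).$$

\subsection{Entropy}

Let $\varphi,\varphi'$ be parametrizations and $p,p'\in\Hy$. An \emph{$(R,\eps)$-map} from $(\varphi,p)$ to $(\varphi',p')$ is a continuous map $\psi:D(p,R)\to\Hy$ such that $\rho(\psi(p),p')\le\eps$ and, for all $a,b\in D(p,R)$,
$$d(\varphi(a),\varphi'(\psi(a)))\le\eps,\qquad |\rho(\psi(a),\psi(b))-\rho(a,b)|\le\eps .$$
Its existence depends only on the points $x=\varphi(p)$ and $x'=\varphi'(p')$. We call $x$ and $x'$ \emph{$(R,\eps)$-close} if there are such maps in both directions.

For $A\subset\La$, let $N(A,R,\eps)$ be the largest cardinality of a subset of $A$ in which no two distinct points are $(R,\eps)$-close. It is finite by compactness. We put
$$\ent(A)=\sup_{\eps>0}\ \limsup_{R\to\infty}\frac1R\log N(A,R,\eps).$$
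Nearby points of the same plaque are close for every $R$, so only transverse separation is counted. In particular, a closed surface has entropy zero.

The definition is modelled on \cite{GLW}, where no condition on leafwise distances is imposed, and on the hyperbolic entropy of Dinh, Nguy\^en and Sibony \cite{DNS}, where $\psi$ must be an isometry taking $p$ to $p'$. Upper bounds in familiar terms are given in Section 5.

\subsection{Three lemmas}

\begin{lemma}\label{lem:plaque}
There is $\delta\in(0,1/10)$ such that, for each $\delta'\in(0,\delta]$, the distances $d(\varphi(a),\varphi(b))$ are bounded away from zero as $\varphi$ ranges over all parametrizations and $\rho(a,b)=\delta'$.

Consequently, the following holds for small $\eps$. If two paths $\alpha,\beta$ in $\Hy$ satisfy $d(\varphi\alpha(t),\varphi\beta(t))\le\eps$ for all $t$, and $\rho(\alpha(t),\beta(t))<\delta$ for one $t$, then $\rho(\alpha(t),\beta(t))<\delta$ for all $t$.
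\end{lemma}

{\sc Proof.} Since $\La$ has a finite atlas, the injectivity radii of its leaves are bounded below. So for small $\delta'$ the continuous function $v\mapsto d(\pi v,\pi g_{\delta'}v)$ does not vanish. For the second assertion, the distance between the paths can never equal $\delta$. $\square$

\medskip
This $\delta$ is fixed from now on.

\begin{lemma}\label{lem:geodesic}
For each $\eta>0$ there is $\eps>0$ with the following property. Let $t\ge1$, and let $\alpha:[0,t]\to\Hy$ preserve distances up to $\eps$, with $\rho(\alpha(0),i)\le\eps$. Then the unit speed ray $\beta$ from $i$ through $\alpha(t)$ satisfies $\rho(\alpha(r),\beta(r))\le\eta$ for all $r\in[0,t]$.
\end{lemma}

{\sc Proof.} Extend $\beta$ to a complete geodesic and write $\alpha(t)=\beta(\ell)$. Let $\beta(s)$ be the projection of $\alpha(r)$, and let $b$ be the distance between these two points. From $\cosh\rho(i,\alpha(r))=\cosh b\cosh s$ we get $\rho(i,\alpha(r))\ge|s|+\log\cosh b$. Adding the analogous inequality at $\alpha(t)$ gives
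$$2\log\cosh b+(|s|+|\ell-s|-\ell)\le5\eps .$$
Hence $b$ is small and $s$ is close to $r$, uniformly in $t$. $\square$

\begin{lemma}\label{lem:lipschitz}
Let $\psi:D(p,R+1)\to\Hy$ be a local diffeomorphism that multiplies lengths of vectors by factors between $(1+\kappa)^{-1}$ and $1+\kappa$, where $\kappa(R+1)<1/4$. Then $\psi$ preserves distances in $D(p,R)$ up to $2\kappa R$.
\end{lemma}

{\sc Proof.} Disks are convex, so $\psi$ is $(1+\kappa)$-Lipschitz and takes $D(p,R)$ into $D(\psi(p),R+1/2)$. Lifting the radii of the latter disk defines on it an inverse branch of $\psi$, which is also $(1+\kappa)$-Lipschitz. By connectedness, it is a left inverse of $\psi$ on $D(p,R)$. $\square$

\section{Invariance under the geodesic flow}

In this section the entropy of $\La$ is arbitrary. We prove a local statement.

\begin{theorem}\label{thm:geodesic}
\begin{enumerate}
\item Let $\lambda$ be an ergodic $h$-invariant probability measure. If there is a Borel set $E$ with $\lambda(E)>0$ and $\ent(\pi E)<1/2$, then $\lambda$ is $g$-invariant.
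\item Every minimal set $M$ of $h$ with $\ent(\pi M)<1/2$ is $g$-invariant.
\end{enumerate}
\end{theorem}

Statement 1 of the Main Theorem follows from this by ergodic decomposition and \cite{BM}.

Call a set $E\subset T^1\La$ \emph{large} if there is $c>0$ such that, for every $T\ge1$, there is $v$ for which $\{u\in[0,T]:h_uv\in E\}$ contains at least $cT$ numbers at mutual distance at least $1$. A nonempty $h$-invariant set is large. By Fubini's theorem, so is a set of positive measure for an $h$-invariant probability. Theorem \ref{thm:geodesic} will be deduced from the following proposition.

\begin{proposition}\label{prop:shear}
Let $E$ be large, with $\ent(\pi E)<1/2$. There are vectors $v_n,v_n'\in E$, numbers $T_n\to\infty$, functions $\theta_n:[-T_n,T_n]\to\R$, a number $a$ with $0<|a|<1/2$ and a choice of sign such that, writing
$$k(\xi)=\pm\frac{\xi}{1+a\xi},\qquad s(\xi)=-\log|k'(\xi)|=2\log(1+a\xi),$$
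the following hold uniformly for $u,u'\in[-T_n,T_n]$, with $\xi=u/T_n$:
\begin{enumerate}
\item[(a)] $d\big(h_uv_n,\ g_{s(\xi)}h_{\theta_n(u)}v_n'\big)\to0$;
\item[(b)] $\theta_n(u)/T_n-k(\xi)\to0$;
\item[(c)] $|\theta_n(u')-\theta_n(u)|-e^{-s(\xi)}|u'-u|\to0$, provided $|u'-u|\le1$.
\end{enumerate}
\end{proposition}

{\sc Proof.} \emph{Step 1: two close points on one horocycle.} Fix a small $\eps>0$. For large $T$ put
$$\tau_0=\log(4T/\delta),\qquad R=2\tau_0+3 .$$
Since $\ent(\pi E)<1/2$, we have $N(\pi E,R,\eps)=o(T)$. Cover $T^1\La$ by finitely many sets of diameter at most $\eps$. If $T$ is large, one of them receives more than $N(\pi E,R,\eps)$ of the $cT$ points given by largeness. So there are $v,v'\in E$ such that
$$v=h_bv',\qquad 1\le|b|\le T,\qquad d(v,v')\le\eps,$$
and $\pi v,\pi v'$ are $(R,\eps)$-close. Let $\psi$ be an $(R,\eps)$-map from $(\varphi_v,i)$ to $(\varphi_{v'},i)$.

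\emph{Step 2: $\psi$ bends the vertical geodesic.} We claim that there is $\tau\in[0,\tau_0]$ with
\begin{equation}\label{eq:bend}
\rho(\psi(ie^\tau),ie^\tau)=\delta/2 .
\end{equation}
Otherwise this distance, which is at most $\eps$ at time $0$, is still less than $\delta/2$ at time $\tau_0$. Consider the paths $\alpha(t)=\psi(ie^t)$ and $\beta(t)=b+ie^t$, for $t\in[0,\tau_0]$. As $\rho(ie^{\tau_0},\beta(\tau_0))\le|b|e^{-\tau_0}\le\delta/4$, they are less than $\delta$ apart at time $\tau_0$. Since $\varphi_{v'}(\beta(t))=\varphi_v(ie^t)$, their images under $\varphi_{v'}$ are $\eps$-close at all times. Lemma \ref{lem:plaque} gives $\rho(\psi(i),b+i)<\delta$. Then $\rho(i,b+i)<\delta+\eps$, which is impossible for $|b|\ge1$.

Now do this for a sequence $\eps_n\to0$, obtaining $v_n,v_n',\psi_n,\tau_n$. Then $\tau_n\to\infty$. Indeed, if $\tau_n$ were bounded along a subsequence, then $d(v_n,v_n')\to0$ would give
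$$d\big(\varphi_{v_n'}(\psi_n(ie^{\tau_n})),\varphi_{v_n'}(ie^{\tau_n})\big)\le\eps_n+d\big(\varphi_{v_n}(ie^{\tau_n}),\varphi_{v_n'}(ie^{\tau_n})\big)\to0,$$
contradicting \eqref{eq:bend} and Lemma \ref{lem:plaque}.

\emph{Step 3: rescaling.} Put $T_n=e^{\tau_n}$ and $\psi_n^*(z)=\psi_n(T_nz)/T_n$. By the choice of $R$, this map is defined on $D(i,\tau_n+3)$. It preserves distances up to $\eps_n$ and moves $i$ by exactly $\delta/2$. Along a subsequence it converges locally uniformly to an isometry $k$ of $\Hy$, with $\rho(k(i),i)=\delta/2$.

Let $z_n=\xi_n+iy_n/T_n$, where $\xi_n\to\xi$ in $[-1,1]$ and $y_n\to y$ in $[1/e,1]$. By \eqref{eq:dist}, for every $q\in\Hy$,
\begin{equation}\label{eq:busemann}
\rho(q,z_n)-\tau_n\longrightarrow\log\frac{|q-\xi|^2}{y\im q}.
\end{equation}
Taking $q=i$ shows that $z_n\in D(i,\tau_n+3)$ for large $n$. Therefore
\begin{equation}\label{eq:busemann2}
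\rho(k(q),\psi_n^*(z_n))-\tau_n\longrightarrow\log\frac{|q-\xi|^2}{y\im q}.
\end{equation}

First take $z_n=i/T_n$, which $\psi_n^*$ moves by at most $\eps_n$. Comparing \eqref{eq:busemann} and \eqref{eq:busemann2}, we see that $k$ preserves the function $|q|^2/\im q$, hence each horocycle based at $0$. So $k$ is $z\mapsto z/(1+az)$ for some real $a$, possibly followed by $z\mapsto-\bar z$. The equality $\rho(k(i),i)=\delta/2$ gives $|a|=2\sinh(\delta/4)\in(0,1/2)$. On the real line, $k$ is the map in the statement.

For general $z_n$ we use the identity
$$\frac{|k(q)-k(\xi)|^2}{\im k(q)}=|k'(\xi)|\,\frac{|q-\xi|^2}{\im q}.$$
It shows that the limit in \eqref{eq:busemann2}, as a function of $k(q)$, is a Busemann function based at $k(\xi)$. Hence $\psi_n^*(z_n)\to k(\xi)$, and then \eqref{eq:dist} gives $T_n\im\psi_n^*(z_n)\to|k'(\xi)|y$.

\emph{Step 4: conclusion.} Put $\theta_n(u)=\re\psi_n(u+i)$. The sequences $\xi_n,y_n$ were arbitrary, and the same argument applies along any subsequence. So we have proved (b), together with
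\begin{equation}\label{eq:height}
\im\psi_n(u+iy)=e^{-s(\xi)}y+o(1),
\end{equation}
uniformly for $|u|\le T_n$ and $y\in[1/e,1]$.

The heights being known, \eqref{eq:dist} lets us read off horizontal displacements from distances, which $\psi_n$ preserves up to $\eps_n$. Applied to $u+i$ and $u'+i$, this gives (c). Applied to $u+i$ and $u+iy$, it gives $\re\psi_n(u+iy)=\theta_n(u)+o(1)$. Thus, uniformly for $t\in[0,1]$,
$$d\Big(\varphi_{v_n}(u+ie^{-t}),\ \varphi_{v_n'}\big(\theta_n(u)+ie^{-s(\xi)-t}\big)\Big)\to0,$$
which is (a). $\square$

\medskip
{\sc Proof of Theorem \ref{thm:geodesic}.} For the second statement, apply Proposition \ref{prop:shear} to $E=M$. By (a) and compactness, $g_{s(\xi)}M$ meets $M$ for every $\xi\in[-1,1]$. Both sets are minimal for $h$, so they coincide. The numbers $s(\xi)$ fill a neighborhood of $0$, and hence $M$ is $g$-invariant.

For the first statement, use the theorems of Birkhoff and Egorov to shrink $E$, keeping its measure positive, so that for each continuous $f$ the averages $\frac1T\int_0^Tf(h_uv)\,du$ converge to $\int f\,d\lambda$ uniformly on $E$ as $T\to\pm\infty$. Apply Proposition \ref{prop:shear}. For every compact interval $J$, every continuous function $F$ on $\R\times T^1\La$ and every sequence $w_n\in E$, we have
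\begin{equation}\label{eq:birkhoff}
\int_JF(\zeta,h_{\zeta T_n}w_n)\,d\zeta\longrightarrow\int_J\int F(\zeta,w)\,d\lambda(w)\,d\zeta,
\end{equation}
as one sees by cutting $J$ into short intervals.

Fix a continuous $f$, an interval $I\subset[-1,1]$ and a step $\ell\in(0,1/2)$. For the integers $j$ with $j\ell\in T_nI$, put $\xi_j=j\ell/T_n$ and $\vartheta_j=\theta_n(j\ell)$. By (c),
$$|\vartheta_{j+1}-\vartheta_j|=\ell e^{-s(\xi_j)}+o(1),\qquad |\vartheta_{j+2}-\vartheta_j|=2\ell e^{-s(\xi_j)}+o(1).$$
So the sequence $(\vartheta_j)$ is monotone when $n$ is large. Summing over all these $j$ but the last, we get from (a)
$$\sum_j\frac{\ell}{T_n}f(h_{j\ell}v_n)=\sum_j\frac{|\vartheta_{j+1}-\vartheta_j|}{T_n}\,e^{s(\xi_j)}f\big(g_{s(\xi_j)}h_{\vartheta_j}v_n'\big)+o(1).$$
The left side is a Riemann sum for $\int_If(h_{\xi T_n}v_n)\,d\xi$. Choose a continuous $F$ with $F(k(\xi),w)=e^{s(\xi)}f(g_{s(\xi)}w)$ for $|\xi|\le1$. By (b), the right side is, up to $o(1)$, a Riemann sum for $\int_{k(I)}F(\zeta,h_{\zeta T_n}v_n')\,d\zeta$.

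Both sums have steps $O(\ell)$ in horocyclic time. By uniform continuity, their errors tend to zero if we let first $n\to\infty$ and then $\ell\to0$. From \eqref{eq:birkhoff} and $|k'|=e^{-s}$ we obtain
$$|I|\int f\,d\lambda=\int_I\left(\int f\circ g_{s(\xi)}\,d\lambda\right)d\xi .$$
Since $I$ is arbitrary, $\lambda$ is invariant under every $g_{s(\xi)}$, and so under the whole flow. $\square$

\section{The opposite horocycle flow}

We now assume $\ent(\La)<1/2$ and prove statements 2 and 3 of the Main Theorem. A second pigeonhole argument shows that many typical geodesics can be made to end at the same point.

\begin{proposition}\label{prop:directions}
Let $E$ be large and $\eta>0$. For all sufficiently large $t$, there are a point $y\in\La$ and a finite set $\Theta\subset T^1_y\La$ such that:
\begin{enumerate}
\item[(a)] $\#\Theta\ge e^{(1-\ent(\La)-\eta)t}$, and distinct vectors of $\Theta$ make an angle of at least $2\pi e^{-t}$;
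\item[(b)] for each $w\in\Theta$ there is $v\in E$ with $d(g_{-r}w,g_{-r}v)\le\eta$ for $1\le r\le t$.
\end{enumerate}
\end{proposition}

{\sc Proof.} Fix a small $\eps$, independent of $t$, and put $T=\delta e^t/2$. Take $v_0$ and at least $cT$ numbers $u_j\in[0,T]$, at mutual distance at least $1$, with $h_{u_j}v_0\in E$. Write $\varphi=\varphi_{v_0}$ and $\gamma_j(r)=u_j+ie^r$, so that $\varphi\gamma_j(r)=\pi(g_{-r}h_{u_j}v_0)$.

Every point of $\La$ is $(t,\eps)$-close to some point of a set realizing $N(\La,t,\eps)$. So there is a point $y$ that is $(t,\eps)$-close to $\varphi(u_j+i)$ for at least $cT/N(\La,t,\eps)$ indices $j$. Keep only these indices. Let $\varphi'$ be a parametrization with $\varphi'(i)=y$, and let $\psi_j$ be a $(t,\eps)$-map from $(\varphi,u_j+i)$ to $(\varphi',i)$. Let $\beta_j$ be the ray from $i$ through $\psi_j\gamma_j(t)$, and let $w_j$ be the opposite of the initial vector of $\varphi'\beta_j$.

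By Lemma \ref{lem:geodesic}, the paths $\varphi\gamma_j$ and $\varphi'\beta_j$ are as close as we wish on $[0,t]$ if $\eps$ is small. This gives (b) for the vectors $w_j$.

Suppose that the angle between $w_j$ and $w_l$ is at most $\eps e^{-t}$. Then $\beta_j$ and $\beta_l$ are $\eps$-close on $[0,t]$, so $\varphi\gamma_j$ and $\varphi\gamma_l$ are close at all these times. As $\rho(\gamma_j(t),\gamma_l(t))\le\delta/2$, Lemma \ref{lem:plaque} gives $\rho(u_j+i,u_l+i)<\delta$, and so $j=l$. Thus a subset $\Theta$ containing a fixed proportion of the $w_j$ has the required separation. For large $t$ it also has the required size. $\square$

\medskip
Let $\nu$ be an ergodic $h$-invariant probability measure. It is $g$-invariant by Theorem \ref{thm:geodesic}. Moreover, each $g_t$ with $t\ne0$ is ergodic, because a $g_t$-invariant function in $L^2(\nu)$ is $h$-invariant by Mautner's lemma.

Fix an integer $q\ge4$ and put $r_j=(j+\frac12)q\log2$. Choose a set $E\subset\operatorname{supp}\nu$ of positive measure on which the empirical measures of the points $g_{-r_j}v$, $0\le j<J$, converge uniformly to $\nu$. Apply Proposition \ref{prop:directions} with $t=Jq\log2$, along a sequence in which $\eta\to0$ and $J\to\infty$. If $m$ is the uniform probability on $\Theta$, then by (b)
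\begin{equation}\label{eq:tonu}
\frac1J\sum_{j=0}^{J-1}(g_{-r_j})_*m\longrightarrow\nu .
\end{equation}

Let $\mathcal P_j$ be nested partitions of the circle $T^1_y\La$ into $2^{qj}$ equal half-open arcs. Choose $j\in\{0,\dots,J-1\}$ uniformly, and then choose $I\in\mathcal P_j$ with probability $m(I)$. Let $p_I$ be the conditional distribution of $m$ among the $2^q$ arcs of $\mathcal P_{j+1}$ contained in $I$. Since $\mathcal P_J$ separates the points of $\Theta$, the chain rule for the Shannon entropy $H$ gives
\begin{equation}\label{eq:shannon}
\mathbb E\,H(p_I)=\frac1J\log\#\Theta\ge(1-\ent(\La)-\eta)\,q\log2 .
\end{equation}

Finally, $g_{-r_j}I$ consists of the inward normals along an arc of length $2\pi2^{-qj}\sinh r_j$ in a circle of radius $r_j$. For large $j$ it is therefore uniformly close, with its parametrization, to an arc of an $h^+$-orbit of length $\pi2^{q/2}$. Its $2^q$ subarcs have length close to $\pi2^{-q/2}$.

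\medskip
{\sc Proof of statement 3.} Suppose $\ent(\La)=0$. By \eqref{eq:shannon}, the mean of $H(p_I)$ tends to its largest possible value $q\log2$. Hence $p_I$ tends in probability to the uniform distribution.

Let $f$ be a continuous function on $T^1\La$ and $u\in\R$, and put $F=f\circ h^+_u-f$. The mean of $F$ on an $h^+$-arc of length $\pi2^{q/2}$ is at most $|u|\,2^{-q/2}\|f\|_\infty$ in absolute value. Let $\omega(q)$ be the largest oscillation of $F$ on an $h^+$-arc of length $\pi2^{-q/2}$. Then \eqref{eq:tonu} gives
$$\left|\int F\,d\nu\right|\le|u|\,2^{-q/2}\|f\|_\infty+\omega(q).$$
Letting $q\to\infty$, we see that $\nu$ is $h^+$-invariant, and hence $PSL(2,\R)$-invariant. The general case follows by ergodic decomposition. $\square$

\medskip
{\sc Proof of statement 2.} Let $M$ be a minimal set of $h$. It is $g$-invariant by Theorem \ref{thm:geodesic}. Take $\nu$ supported in $M$, and $q=4$.

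For small $\eta$, the right side of \eqref{eq:shannon} is at least $2\log2$. Now $H(p_I)\le4\log2$ always, and $H(p_I)\le\log2$ if $p_I$ charges at most two arcs. So with probability at least $1/3$, it charges at least three. In that case every $w\in\Theta\cap I$ has a partner in $\Theta\cap I$ at an angle between $|I|/32$ and $|I|$. By (b), the images of both vectors under $g_{-r_j}$ lie within $\eta$ of $M$. Passing to the limit in \eqref{eq:tonu}, we find that the closed set
$$M'=\{v\in M:\ h^+_uv\in M\text{ for some }u\text{ with }\pi/8\le|u|\le4\pi\}$$
has $\nu(M')\ge1/3$.

We finish with a variant of an argument of Ghys (see \cite{MMV}). For $v\in M$, let $K(v)$ be the set of $x\in\R$ such that $\varphi_v$ takes the unit vectors of $\Hy$ pointing away from $x$ into $M$. Since $M$ is invariant under $g$ and $h$, it is enough to check this for one such vector. The set $K(v)$ is closed, it is nonempty for $v\in M'$, and
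$$K(h_uv)=K(v)-u,\qquad K(g_tv)=e^tK(v).$$
The distance from $0$ to $K(v)$ is a lower semicontinuous function of $v$, and $g_t$ multiplies it by $e^t$. By Poincar\'e recurrence it is $0$ or $\infty$ almost everywhere. By $h$-invariance and Fubini's theorem, $K(v)$ is then almost surely either empty or all of $\R$.

Since $\nu(M')>0$, the set $M$ contains the unit tangent bundle of a leaf $L$. By minimality, $M=\pi^{-1}(\overline L)$ and $\overline L$ is a minimal sublamination. Conversely, the unit tangent bundle of a minimal sublamination contains a minimal set of $h$, and so it equals that set. $\square$

\section{A lamination of entropy $1/2$}

\begin{theorem}\label{thm:example}
There is a compact lamination $\La$ by hyperbolic Riemann surfaces with $\ent(\La)=1/2$, and a nonempty compact $h$-invariant set in $T^1\La$ that is disjoint from its image under $g_t$ for every $t\neq0$.
\end{theorem}

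Any invariant measure and any minimal set inside this compact set violate statements 1 and 2, so this completes the proof of the Main Theorem.

The idea is to start with the closed horocycles around a cusp, unwrap the cusp, and make it accumulate on a closed surface while adding as little information as possible.

\subsection{An economical map to a closed surface}

Let $S_1$ be a closed hyperbolic surface, smoothly embedded in a Euclidean space. For $k\ge0$ and $j\in\Z$, let
$$Q_{k,j}=[j2^k,(j+1)2^k]\times[1,2^k]\subset\Hy .$$

\begin{lemma}\label{lem:decoration}
There is a smooth map $\Phi:\Hy\to S_1$ such that:
\begin{enumerate}
\item[(a)] its lifts $\tilde\Phi:\Hy\to\Hy$ are $2$-bi-Lipschitz diffeomorphisms;
\item[(b)] on any unit disk centered at a point of imaginary part $e^t\ge1$, it is within $O((1+t)^{-2})$ of a local isometry in each $C^m$ norm;
\item[(c)] for each $k$, its restrictions to the squares $Q_{k,j}$, $j\in\Z$, give at most $C(k+1)^C$ different maps up to horizontal translation.
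\end{enumerate}
\end{lemma}

{\sc Proof.} Let $\eps_k=\eps_0(k+1)^{-3}$ for $k\ge0$, with $\eps_0$ small, and let $\eps_k=0$ for $k<0$. For $k\ge0$ choose a \emph{rounding map} of $T^1S_1$ that moves points by at most $\eps_k$ and takes $O(\eps_k^{-3})$ values. For $k<0$ the rounding map is the identity.

Using the right action of $PSL(2,\R)$ on $T^1S_1$, write $h_uv=v\exp(uU)$ and $g_{\log2}v=v\mathbf a$. The linear map $Z\mapsto Z'=\frac12\operatorname{Ad}(\mathbf a^{-1})Z$ of the Lie algebra fixes $U$ and has eigenvalues $1,\frac12,\frac14$. So it has norm one for a suitable norm.

We construct rows of vectors $(v_{k,j})_{j\in\Z}$, going downwards in $k$. Start at a large level $k_0$ with the vectors $h_jv$, rounded at that level. If $v_{k,j+1}=v_{k,j}\exp Z$ with $Z$ close to $U$, define $v_{k-1,2j}$ and $v_{k-1,2j+1}$ by rounding, at level $k-1$, the vectors
$$v_{k,j}\mathbf a\qquad\text{and}\qquad v_{k,j}\mathbf a\exp Z' .$$
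Since $v_{k,j+1}\mathbf a=v_{k,j}\mathbf a\exp(2Z')$, both new steps equal $\exp Z'$ before rounding. By induction, the steps at level $k$ satisfy
\begin{equation}\label{eq:steps}
|Z-U|\le C\sum_{l\ge k}\eps_l .
\end{equation}
For small $\eps_0$, such a $Z$ is determined by the pair $(v_{k,j},v_{k,j+1})$. So this pair determines all the vectors lying below and between its two members. Letting $k_0\to\infty$ along a diagonal subsequence, we obtain vectors $v_{k,j}$ for all $k,j\in\Z$ with the same properties.

Let $\varphi_{k,j}:\Hy\to S_1$ be the parametrization taking the downward vector at $2^k(j+i)$ to $v_{k,j}$. By construction and \eqref{eq:steps}, the maps of neighboring vertices agree up to $O(\sum_{l\ge k-1}\eps_l)$ on disks of bounded radius around these vertices, in each $C^m$ norm. Take a smooth $\chi\ge0$ supported in $(-1,1)$ whose integer translates sum to $1$. Define $\Phi(x+iy)$ as the point of $S_1$ nearest to
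$$\sum_{k,j}\chi(\log_2y-k)\,\chi(2^{-k}x-j)\,\varphi_{k,j}(x+iy).$$
Then (b) holds. The derivative of $\Phi$ is everywhere within $O(\eps_0)$ of an isometry, so $\tilde\Phi$ is a covering of $\Hy$, and (a) follows. The restriction of $\Phi$ to $Q_{k,j}$ is determined, up to translation, by $v_{k,j}$ and $v_{k,j+1}$. This gives (c). $\square$

\subsection{The lamination}

Let $S_0$ be a twice-punctured torus with a complete hyperbolic metric of finite area. Let $\hat S$ be an infinite cyclic cover in which the loop around each puncture generates the deck group $\langle\sigma\rangle$. Then $\hat S$ is the union of a \emph{core}, on which $\sigma$ acts cocompactly, and two half-planes. We identify each half-plane isometrically with $\{\im z\ge1\}$ so that $\sigma(z)=z+1$, reversing orientation if necessary. The \emph{height} is the $1$-Lipschitz function equal to $\log\im z$ on the half-planes and to $0$ on the core. We extend $x=\re z$ smoothly to the core so that $x\circ\sigma=x+1$.

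Define a map $F=(F_0,F_1)$ from $\hat S$ to a Euclidean space as follows. The component $F_0$ is the projection to $S_0$ followed by a smooth embedding of the compact torus. The component $F_1$ vanishes on the core. On each half-plane it is $\Phi$ multiplied by a smooth function of $\im z$ that vanishes near $1$ and equals $1$ on $[2,\infty)$.

Let $X$ be the closure, in the local $C^\infty$ topology, of the set of maps $F\circ\varphi$, where $\varphi$ ranges over the parametrizations of $\hat S$. All derivatives of $F$ are bounded, so $X$ is compact, and $PSL(2,\R)$ acts on it by precomposition. The elements of $X$ are of two kinds:
\begin{enumerate}
\item the first component is a parametrization of $S_0$;
\item the first component is constant, equal to one of the two punctures, and the second is a locally isometric covering of $S_1$.
\end{enumerate}
In both cases the element is an immersion, and its stabilizer is discrete and torsion-free. The implicit function theorem, applied to two coordinates of the value at $i$, provides flow boxes for the quotient $\La$ of $X$ by the rotations about $i$. So $\La$ is a compact lamination by hyperbolic surfaces, and $T^1\La=X$.

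The surface $\hat S$ covers a dense leaf. A point $z$ of large height is close in $\La$ to the point $\Phi(z)$ of the compact leaf attached to its half-plane.

\medskip
{\sc Proof of Theorem \ref{thm:example}.} The elements of the first kind project equivariantly to $T^1S_0$. Those lying over a given closed horocycle form the required compact invariant set. By Theorem \ref{thm:geodesic}, $\ent(\La)\ge1/2$.

It remains to bound the entropy from above. Parametrizations depend continuously on the vector, so it is enough to count points of the dense leaf. Fix $\eps>0$ and a small $\eta>0$, and let $R$ be large.

\emph{Points of height at least $3R$.} Let $z,z'$ be two such points of the same half-plane, with $\Phi(z)$ sufficiently close to $\Phi(z')$. For suitable lifts $\tilde\Phi_1,\tilde\Phi_2$, the map $\psi=\tilde\Phi_2^{-1}\tilde\Phi_1$ takes $z$ within $\eps$ of $z'$, and $\Phi\circ\psi=\Phi$. As long as a point and its image have height at least $R$, the map $\psi$ changes lengths by a factor $1+O(R^{-2})$. Following radii from $z$, we see that this remains so on all of $D(z,R+1)$. By Lemma \ref{lem:lipschitz} and symmetry, $z$ and $z'$ are $(R,\eps)$-close. These points thus contribute a bounded amount to the count.

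\emph{Points of height less than $3R$.} Let $z$ have height in $[t-1,t)$, where $t$ is an integer. Let $k$ be the least integer with $2^k\ge e^{t+R/2+\eta R}$, and let $j=\lfloor2^{-k}x(z)\rfloor$. We record the following data:
\begin{itemize}
\item the integer $t$;
\item the restriction of $\Phi$ to $Q=Q_{k,j-1}\cup Q_{k,j}\cup Q_{k,j+1}$, up to translation;
\item the position of $\sigma^{-j2^k}z$ in $\hat S$, up to distance $\eps$.
\end{itemize}
For given $t$, the last item takes $O(2^ke^{-t})$ values. By Lemma \ref{lem:decoration}(c), there are at most $O(R^Ce^{R/2+\eta R})$ records. We finish by showing that points $z,z'$ with the same record are $(R,\eps)$-close.

Let $\Omega\subset\hat S$ be the union of the core and the two copies of $Q$. For any constant $C_0$ and large $R$, the following holds:

\medskip
(*) Every point of height at most $\eta R$ and at distance at most $R+C_0$ from $z$ lies in the interior of $\Omega$.

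\medskip
Indeed, a path of that length from $z$ to such a point has maximal height at most $(R+C_0+t+\eta R)/2$. So the variation of $x$ along it is $O(Re^{(R+t+\eta R)/2})$, which is less than $2^k$.

Let $j'$ be the index of $z'$, let $m=(j'-j)2^k$, and put $\Phi'=\Phi(\,\cdot+m)$. The maps $\Phi$ and $\Phi'$ agree on $Q$. Choose lifts that agree there, and put $\Psi=(\tilde\Phi')^{-1}\tilde\Phi$. This is a diffeomorphism of $\Hy$ that fixes $Q$ pointwise. Define $\psi$ to be $\Psi$ on the half-planes and the identity on the core, wherever this makes sense.

Follow a geodesic $\gamma$ of length at most $R+1$ from $z$. When $\gamma(r)\in\Omega$, the map $\psi$ fixes it. When $\gamma(r)\notin\Omega$, also $\psi\gamma(r)\notin\Omega$. As long as the image path has length at most $R+2$, (*) shows that both of these points have height greater than $\eta R$. In particular the image stays in its half-plane, and $\psi$ changes lengths by a factor $1+O(R^{-2})$. So the image path never attains length $R+2$, and these conclusions hold along the whole geodesic.

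By Lemma \ref{lem:lipschitz}, a lift of $\sigma^m\psi$ to the universal cover preserves distances up to $\eps$ on the disk of radius $R$. Also, $\sigma^m\psi(z)$ is within $\eps$ of $z'$. It remains to compare a point $b$ of this disk with $\sigma^m\psi(b)$ in $\La$. If $b$ has height at most $\eta R/2$, then by (*) a large disk around it lies in $\Omega$, where $F\circ\sigma^m=F$. Otherwise both points have large height, lie in the same half-plane and have the same image under $\Phi$. In either case they are $\eps$-close in $\La$ when $R$ is large.

The same construction works from $z'$ to $z$. Hence $\ent(\La)\le1/2+\eta$ for every small $\eta$. $\square$

\begin{remark}
This lamination is not minimal. We do not claim that $1/2$ remains the exact threshold among minimal laminations.
\end{remark}

\section{Some consequences and final remarks}

\subsection{Large circles and disks}

By the circle and the disk of center $x$ and radius $r$ we mean the images of normalized length on $\partial D(i,r)$ and normalized area on $D(i,r)$ under a parametrization with $\varphi(i)=x$. Bonatti and G\'omez-Mont \cite{BG} proved that disks equidistribute for a class of Riccati foliations, and Matsumoto \cite{Matsumoto2} showed that this fails for general foliations.

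Any limit of circles of radii tending to infinity, lifted to $T^1\La$ by their outward normals, is $h$-invariant. Disks are averages of circles. The Main Theorem therefore gives:

\begin{corollary}\label{cor:circles}
If $\ent(\La)<1/2$, every limit of circles or disks with arbitrary centers and radii tending to infinity is harmonic. If the harmonic measure is unique, they converge to it uniformly in the center.
\end{corollary}

\subsection{Smooth foliations}

Let $\Fc$ be a smooth foliation of codimension $n$ of a closed manifold by hyperbolic Riemann surfaces, with smooth leafwise complex structure. Its Poincar\'e metric is H\"older continuous \cite{DNS}. Let $\Lambda$ be the exponential growth rate in $R$ of the largest norm of the derivative of holonomy along a path of Poincar\'e length at most $R$. Then
$$\ent(\Fc)\le n\Lambda .$$

Indeed, given $\eta>0$, there is $R_0$ such that holonomy along paths of length at most $R_0$ is $e^{(\Lambda+\eta)R_0}$-Lipschitz on small normal disks. Take two points of a flow box whose transverse coordinates differ by at most $e^{-(\Lambda+2\eta)R}$. Iterating the Lipschitz bound, we can project the disk of radius $R+1$ around the first point onto the leaf of the second along normal disks, moving points by $O(e^{-\eta R})$. By H\"older continuity, this changes lengths by a factor exponentially close to $1$. By Lemma \ref{lem:lipschitz}, the two points are $(R,\eps)$-close as soon as their plaque coordinates differ by a small multiple of $\eps$. So the count is $O(e^{n(\Lambda+2\eta)R})$.

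\begin{corollary}
If $n\Lambda<1/2$, the horocycle flow of $\Fc$ is minimal if and only if $\Fc$ is, and it is uniquely ergodic if and only if $\Fc$ has a unique harmonic measure. If the derivative of holonomy grows subexponentially, the horocycle flow is uniquely ergodic if and only if $\Fc$ has a unique transverse invariant measure up to scaling.
\end{corollary}

Riemannian foliations, treated in \cite{ADMV2}, have $\Lambda=0$.

\subsection{Actions of surface groups}

Let $\Gamma\backslash\Hy$ be a closed hyperbolic surface, and put $\Gamma_R=\{\gamma\in\Gamma:\rho(i,\gamma i)\le R\}$. Let $\Gamma$ act by homeomorphisms on a compact metric space $Y$. The entropy of the action, in the sense of \cite{GLW}, is the supremum over $\eps$ of the exponential growth rate of the maximal number of points of $Y$ that are pairwise $\eps$-separated by elements of $\Gamma_R$.

Taking the identity as $(R,\eps)$-map shows that this number bounds the entropy of the suspension $\Gamma\backslash(\Hy\times Y)$. So the Main Theorem applies to every action of entropy less than $1/2$. In particular:

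\begin{corollary}
If the action has zero entropy and a unique invariant probability measure $m$, then for every continuous $f$,
$$\frac1{\#\Gamma_R}\sum_{\gamma\in\Gamma_R}f(\gamma y)\longrightarrow\int f\,dm\qquad\text{uniformly in }y\in Y.$$
\end{corollary}

{\sc Proof.} By statement 3 and Corollary \ref{cor:circles}, disks in the suspension converge uniformly to the normalized product of area and $m$. We may assume $f\ge0$. Test this convergence on $\sum_\gamma\beta(\gamma z)f(\gamma y)$, where $\beta\ge0$ is continuous, has integral one and is supported in $D(i,\eps)$. The integral over $z\in D(i,R)$ lies between the sums of $f(\gamma y)$ over $\Gamma_{R-\eps}$ and over $\Gamma_{R+\eps}$. Let $R\to\infty$ and then $\eps\to0$, and divide by the result for $f=1$. $\square$

\subsection{Laminations of arbitrary entropy}

Without any bound on the entropy, Corollary \ref{cor:circles} has an almost everywhere substitute. Let $\mu$ be a harmonic measure, and let $\nu$ be its lift invariant under $g$ and $h$, given by \cite{BM}. Let $\nu_x$ be the conditional measure of $\nu$ on $T^1_x\La$.

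\begin{theorem}
For $\mu$-almost every $x$ such that $\nu_x$ is not a Dirac mass, every limit of the circles centered at $x$, as the radius tends to infinity, is harmonic.
\end{theorem}

{\sc Proof.} Let $f$ be a real function whose leafwise derivatives of all orders are continuous, and let $u(x,r)$ be its mean on the circle of center $x$ and radius $r$. The function $u$ and its derivatives in $r$ are bounded. By Darboux's equation, the mean of $\Delta f$ on this circle is
$$u_{rr}+\coth r\;u_r=\Delta u .$$
Let $A$ and $U$ be the generators of $g$ and $h$. They are skew-symmetric on $L^2(\nu)$, and $\Delta=A^2+U^2+A$ on functions lifted from $\La$. Pairing the equation with $2u_r+u$ in $L^2(\nu)$ gives
\begin{multline*}
\frac{d}{dr}\Big(\|u_r\|^2+\|Au\|^2+\|Uu\|^2+\langle u_r,u\rangle+\tfrac12\|u\|^2\Big)\\
=-\|u_r-Au\|^2-\|Uu\|^2-(\coth r-1)\big(2\|u_r\|^2+\langle u_r,u\rangle\big).
\end{multline*}
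The quantity being differentiated is nonnegative, and the last term is integrable on $[1,\infty)$. Hence $\|u_r-Au\|^2+\|Uu\|^2$ is integrable there.

At a vector $v\in T^1_x\La$ we have $(u_r-Au)^2+(Uu)^2=|\nabla u-u_rv|^2$. The integral of this against $\nu_x$ is at least $u_r^2$ times the variance of $\nu_x$. So $\int_1^\infty u_r(x,r)^2\,dr<\infty$ for almost every $x$ at which this variance is positive. Since the higher derivatives are bounded, $u_r$ and $u_{rr}$ tend to zero at such a point, and so does the mean of $\Delta f$. It is enough to apply this to countably many $f$ whose Laplacians are uniformly dense in the range of $\Delta$. $\square$

\end{document}
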